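\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\qedsymbol}{\bf q.e.d.}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hh}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\Den}{\operatorname{Den}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{Id}}

\title{\bf Quasi-conformal and Topological Classification of the Limbs of the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Branner--Fagella homeomorphism between two limbs of the Mandelbrot set with the same denominator is the restriction of a quasi-conformal homeomorphism of the plane, as Branner and Fagella conjectured. Conversely, limbs with different denominators are not homeomorphic. The arc of symmetry of each limb is a quasi-arc. For limbs of other hyperbolic components, equal denominators do not guarantee even a topological extension to a neighborhood. Local connectivity of the Mandelbrot set is never assumed.
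\end{abstract}

\tableofcontents

\section{Introduction}

The Mandelbrot set $M$ consists of the parameters $c$ for which the filled Julia set $K_c$ of $Q_c(z)=z^2+c$ is connected. Many of its pieces resemble each other. One would like to know which of them are homeomorphic, and how regular the homeomorphisms are. We start from some standard facts \cite{DH1,Mi}.
\begin{enumerate}
\item $M$ is compact, connected and full. External rays with periodic arguments land at roots of hyperbolic components. Those with strictly preperiodic arguments land at {\em Misiurewicz points}, which are dense in $\partial M$.
\item The boundary of a hyperbolic component $\Omega$ is parametrized by the {\em internal argument}, and the root has argument $0$. At each other rational argument $r/s$ a {\em satellite} component is attached.
\item Except for the component $\Omega_0$ bounded by the main cardioid, each component has two rays landing at its root. They cut off an open set containing the component, called its {\em wake}.
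\end{enumerate}
All fractions are in lowest terms. The wake of the satellite at $r/s$ is the {\em $r/s$-subwake} of $\Omega$, and its intersection with $M$ is the {\em $r/s$-limb} of $\Omega$. A limb does not contain its root. For $\Omega=\Omega_0$ we denote the satellite at $p/q$, its wake and the limb by $\Omega_{p/q}$, $\W_{p/q}$ and $M_{p/q}$.

Branner and Fagella \cite{BF1} constructed by surgery a homeomorphism
\[ \Phi=\Phi^q_{pp'}:M_{p/q}\longrightarrow M_{p'/q}, \]
holomorphic in the interior. In \cite{BF2} they extended it to a neighborhood of the limb without its root, quasi-conformally outside the limb. They conjectured that $\Phi$ is the restriction of a quasi-conformal map; see the introduction of \cite{LP1}. Lomonaco and Petersen \cite{LP2} proved the weaker form of this conjecture which concerns only the satellite copy of $M$ inside the limb. They had shown in \cite{LP1} that the canonical map between satellite copies with different denominators is not quasi-conformal, although it is a homeomorphism. In another direction, Dudko and Schleicher \cite{DS} proved that two limbs with equal denominators of any one hyperbolic component are homeomorphic. Their maps preserve periods rather than the embedding in the plane.

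We prove the conjecture for the whole limb, and we determine exactly which limbs $M_{p/q}$ are homeomorphic.

\begin{maintheorem}\label{A}
For all $p/q$ and $p'/q$ there is a quasi-conformal homeomorphism $F:\C\to\C$ which maps $\W_{p/q}$ onto $\W_{p'/q}$ and coincides with $\Phi^q_{pp'}$ on $M_{p/q}$.
\end{maintheorem}

Since $\Phi$ is compatible with tuning \cite[Sect.~5.7]{BF1}, this contains the main theorem of \cite{LP2}. Complex conjugation composed with $\Phi^q_{p(q-p)}$ is an involution $\mathcal I_{p/q}$ of $M_{p/q}$, whose fixed points form an arc \cite[Theorem B]{BF1}.

\begin{maintheorem}\label{B}
The involution $\mathcal I_{p/q}$ extends to an orientation reversing quasi-conformal homeomorphism of $\C$. The closure of its arc of symmetry is a quasi-arc.
\end{maintheorem}

\begin{maintheorem}\label{C}
Given $p/q$ and $p'/q'$, the following are equivalent.
\begin{enumerate}
\item $q=q'$.
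\item $M_{p/q}$ and $M_{p'/q'}$ are homeomorphic.
\item The closures of $M_{p/q}$ and $M_{p'/q'}$ are homeomorphic.
\item A quasi-conformal homeomorphism of $\C$ maps $M_{p/q}$ onto $M_{p'/q'}$.
\end{enumerate}
\end{maintheorem}

Counting branches does not prove Theorem \ref{C}, since every limb has branch points of all orders. The invariant we use also gives a rigidity statement.

\begin{maintheorem}\label{D}
Let $\phi$ be a homeomorphism between two limbs of arbitrary hyperbolic components. For every hyperbolic component $\Omega$ in the first limb, $\phi(\Omega)$ is a hyperbolic component, and $\phi:\partial\Omega\to\partial\phi(\Omega)$ either preserves all internal arguments or changes the sign of all of them.
\end{maintheorem}

In view of \cite{DS} one may hope that Theorem \ref{A} holds for the limbs of every hyperbolic component. This is false.

\begin{maintheorem}\label{E}
Let $q,s\ge3$, $s\ne q$ and $r'\not\equiv\pm r \pmod s$. Then no homeomorphism from the $r/s$-limb to the $r'/s$-limb of $\Omega_{p/q}$ extends to a homeomorphism between neighborhoods in $\C$.
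\end{maintheorem}

The $1/5$-limb and the $2/5$-limb of $\Omega_{1/3}$ are an example. We do not obtain a bound on the dilatation in Theorem \ref{A} that is independent of $q$, nor a complete classification of the limbs of an arbitrary component.

Theorem \ref{A} rests on two auxiliary results. Theorem \ref{F} says that a deformation prescribed in B\"ottcher coordinates depends quasi-regularly on the parameter, with the dilatation of the deformation itself. The principle of passing from dynamical to parameter dilatation is due to Lyubich \cite{Ly}, and \cite{LP2} gives a version for satellite copies which needs no bounds on moduli. Our proof uses Lyubich's vertical vector fields and the contraction argument of Thurston and Epstein \cite{E}. An approximation then lets us treat the sectors of the surgery, and so the whole limb at once. Theorem \ref{G} says that wakes are quasi-discs, which takes care of the root. Its proof uses the Buff form \cite{PZ}, which also appears in \cite{LP2}. Finer descriptions of rays near parabolic parameters are given in \cite{K}; we do not need them.

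Sect.~\ref{prelim} fixes notation and tools. Theorems \ref{F} and \ref{G} are stated and proved in Sects.~\ref{families} and \ref{wakes}. Sect.~\ref{surgery} contains the surgery and the proof of Theorem \ref{A}, and Sect.~\ref{invol} the proof of Theorem \ref{B}. Sect.~\ref{branch} is combinatorial and proves Theorems \ref{C}, \ref{D} and \ref{E}.

\section{Preliminaries}\label{prelim}

\subsection{Dynamics of Quadratic Polynomials}

Let $\T=\R/\mathbb Z$ and $\Hh=\{\zeta=\rho+i\theta\mid \rho>0,\ \theta\in\T\}$. We write the inverse B\"ottcher map as
\[ \psi_c(\zeta)=e^{2\pi\zeta}-\tfrac c2\,e^{-2\pi\zeta}+\cdots,\qquad \psi_c(2\zeta)=Q_c(\psi_c(\zeta)). \]
For $c\in M$ it is an isomorphism from $\Hh_c:=\Hh$ onto $\C\setminus K_c$. For $c\notin M$ the critical value has a coordinate $\zeta(c)=\rho(c)+i\theta(c)$. Then $\psi_c$ is univalent on the set $\Hh_c$ obtained from $\Hh$ by deleting the horizontal segments which join the boundary to the iterated preimages of $\zeta(c)$ under doubling. The set $\Hh_c$ is forward invariant and contains $\{\rho>\rho(c)/2\}$. The map $(c,\zeta)\mapsto\psi_c(\zeta)$ is holomorphic on the open set $\{\zeta\in\Hh_c\}$.

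The map $c\mapsto\zeta(c)$ is an isomorphism $\C\setminus M\to\Hh$, with inverse $\psi_M$. By Lindel\"of's theorem, if $\psi_M$ has a limit along a curve ending at $i\theta_0$, it has the same limit in every sector $|\theta-\theta_0|\le C\rho$.

Let $O=O_{p/q}\subset\T$ be the cycle with rotation number $p/q$ under doubling. It cuts $\T$ into closed arcs $J_0,\dots,J_{q-1}$, in positive cyclic order, with $0\in J_0$. Indices are taken modulo $q$. Doubling maps $J_i$ bijectively onto $J_{i+p}$ for $i\ne0$. The arc $J_p=[\theta^-,\theta^+]$ has length $1/(2^q-1)$, and the rays with arguments $\theta^\pm$ bound $\W_{p/q}$. For $c\in\W_{p/q}$ the dynamical rays with arguments in $O$ land at a repelling fixed point $\alpha_c$; see \cite{Mi}.

\subsection{Tools}

We refer to \cite{A} for quasi-conformal maps. A Beltrami coefficient with compact support and norm less than $1$ has a unique {\em normalized solution} $w(z)=z+O(1/z)$, which depends holomorphically on the coefficient. Under uniform bounds on norm and support the normalized solutions form a compact family, and they converge if the coefficients converge almost everywhere.

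We call a continuous map $u$ {\em $k$-quasi-regular} if $u\in W^{1,2}_{loc}$ and $|\overline\partial u|\le k|\partial u|$ almost everywhere. Constants are allowed. A locally bounded sequence of such maps is normal, and its limits are $k$-quasi-regular.

A holomorphic motion over a disc extends to a holomorphic motion of $\C$ \cite{Sl}. The maps of the motion are quasi-conformal, and their Beltrami coefficients depend holomorphically on the parameter \cite{BR}. A quasi-conformal homeomorphism between quasi-discs extends to a quasi-conformal homeomorphism of the sphere.

An increasing quasi-symmetric homeomorphism $\Theta$ of $\R$ has the {\em Beurling--Ahlfors extension}
\begin{multline*}
E_\Theta(\rho+i\theta)=\int_0^1\big(\Theta(\theta+s\rho)-\Theta(\theta-s\rho)\big)\,ds\\
+\frac i2\int_0^1\big(\Theta(\theta+s\rho)+\Theta(\theta-s\rho)\big)\,ds .
\end{multline*}
It is a quasi-conformal homeomorphism of the right half plane with boundary values $i\theta\mapsto i\Theta(\theta)$. For an interval $J$ let $T(J)$ be the open triangle of points with $[\theta-\rho,\theta+\rho]\subset\operatorname{int}J$. We extend an increasing affine map $\theta\mapsto a\theta+b$ as $\zeta\mapsto a\zeta+ib$. The formula shows:
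\begin{itemize}
\item[(E1)] If $\Theta_1\circ A=A'\circ\Theta_2$ on $J$, with $A,A'$ increasing and affine, then $E_{\Theta_1}\circ A=A'\circ E_{\Theta_2}$ on $T(J)$.
\item[(E2)] $\operatorname{Re}E_\Theta$ increases along horizontal lines.
\item[(E3)] If $\Theta(\theta_0+x)+\Theta(\theta_0-x)$ is constant, then $E_\Theta$ maps the horizontal line at height $\theta_0$ to the one at height $\Theta(\theta_0)$.
\end{itemize}

\section{Families of Deformations}\label{families}

A closed set $X\subset\Hh$ is {\em admissible} if $2X\subset X$, if it contains all points with large $\rho$, and if with each point it contains the horizontal half line to its right. A Beltrami coefficient $\mu$ on $\Hh$ is {\em $X$-invariant} if $\|\mu\|_\infty<1$, $\mu=0$ for large $\rho$, and $\mu(2\zeta)=\mu(\zeta)$ for almost every $\zeta\notin X$. Set
\[ \N_X=M\cup\{c\notin M\mid\zeta(c)\notin X\},\qquad X'=\{\zeta\mid2\zeta\in X\}. \]
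For $c\in\N_X$ we have $X'\subset\Hh_c$ and $Q_c^{-1}(\psi_c(X))=\psi_c(X')$.

Define $\mu_c$ on $\C$ as follows. It is $(\psi_c)_*\mu$ on $\psi_c(X)$. At other escaping points it is the pull-back from the first point of the orbit in $\psi_c(X)$. It is $0$ on $K_c$. Then $Q_c^*\mu_c=\mu_c$ off $\psi_c(X)$, and $\mu_c=(\psi_c)_*\mu$ on all of $\psi_c(\Hh_c)$. In particular, enlarging $X$ does not change $\mu_c$ as long as $c\in\N_X$.

Let $k=\|\mu\|_\infty$. For $|t|<1/k$ let $w_{c,t}$ be the normalized solution for $t\mu_c$, and set $\Psi_{c,t}=w_{c,t}\circ\psi_c$. We omit $t$ when $t=1$. Define $u(c)$ by
\begin{equation}\label{defu}
\Psi_c(\zeta)=e^{2\pi\zeta}-\tfrac12u(c)\,e^{-2\pi\zeta}+\cdots\qquad(\rho\text{ large}).
\end{equation}
For a finite nonempty set $B\subset\T$ with $2B\subset B$, the unions of sectors
\[ X_B=\{\rho\ge\dist(\theta,B)\}\quad\subset\quad Y_B=\{\rho\ge\tfrac12\dist(\theta,B)\} \]
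are admissible.

\begin{maintheorem}\label{F}
If $\mu$ is $X_B$-invariant and $k=\|\mu\|_\infty$, then $u$ is $k$-quasi-regular in the interior of $\N_{Y_B}$ and holomorphic in the interior of $M$.
\end{maintheorem}

The last assertion holds for every admissible set.

\begin{lemma}\label{interior}
In the interior of $M$, the function $u$ is holomorphic and $w_{c,t}$ depends continuously on $(c,t)$.
\end{lemma}

\begin{proof}
Near $c_0\in\operatorname{int}M$, extend the holomorphic motion $\psi_c\circ\psi_{c_0}^{-1}$ to a holomorphic motion $H_c$ of $\C$. The map $w_{c,t}\circ H_c$ is normalized. Its coefficient is $t\mu_{c_0}$ off $K_{c_0}$ and that of $H_c$ on $K_{c_0}$. So it depends holomorphically on $(c,t)$, and hence so does $\Psi_{c,t}=w_{c,t}\circ H_c\circ\psi_{c_0}$.
\end{proof}

\subsection{The Quadratic-like Case}

\begin{proposition}\label{compact}
Let $X=\{\rho\ge h(\theta)\}$, where $h$ is continuous, positive and satisfies $h(2\theta)<2h(\theta)$. If $\mu$ is $X$-invariant, then $u$ is $k$-quasi-regular on the open set $\N_X$.
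\end{proposition}

In this case $X\subset\operatorname{int}X'$. The Jordan domains $V_{c,t}=\C\setminus\Psi_{c,t}(X)$ and $V'_{c,t}=\C\setminus\Psi_{c,t}(X')$ therefore satisfy $\overline{V'_{c,t}}\subset V_{c,t}$. The map $f_{c,t}=w_{c,t}\circ Q_c\circ w_{c,t}^{-1}$ is holomorphic on $V_{c,t}$ and maps $V'_{c,t}$ properly onto $V_{c,t}$ with degree two. We shall show that for fixed $t$ these maps form a Riemann surface, which moves holomorphically with $t$.

\begin{lemma}\label{cont}
$\Psi_{c,t}$ and $f_{c,t}$ depend continuously on $(c,t)$, for locally uniform convergence.
\end{lemma}

\begin{proof}
We adapt the continuity argument of \cite{DH2}. Let $(c_n,t_n)\to(c_0,t_0)$. By Lemma \ref{interior} we may assume $c_0\notin\operatorname{int}M$. Let $w$ be a limit of a subsequence of $w_{c_n,t_n}$. Then $w\circ\psi_{c_0}$ has coefficient $t_0\mu$, and $w\circ Q_{c_0}\circ w^{-1}$ is holomorphic off $w(\psi_{c_0}(X))$. So the coefficient of $w$ is $t_0\mu_{c_0}+\sigma$, where $\sigma$ is supported on $K_{c_0}$ and $Q_{c_0}$-invariant. If $c_0\notin M$, then $K_{c_0}$ has zero area and $w=w_{c_0,t_0}$.

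Suppose $c_0\in\partial M$. The normalized solution $v_s$ for $s\sigma$, $|s|<1/\|\sigma\|_\infty$, conjugates $Q_{c_0}$ to some $Q_{c(s)}$. The function $c(s)$ is holomorphic, takes values in $M$, and $c(0)\in\partial M$. So it is constant. Thus $v_1$ commutes with $Q_{c_0}$, and by uniqueness of the B\"ottcher map it is the identity off $K_{c_0}$. Comparing coefficients gives $w=w_{c_0,t_0}\circ v_1$. Hence $w\circ\psi_{c_0}=\Psi_{c_0,t_0}$ and $w\circ Q_{c_0}\circ w^{-1}=f_{c_0,t_0}$.
\end{proof}

Fix $(c_0,t_0)$ and write $f,V,V'$ for the corresponding objects. Call a function $\xi$ {\em vertical} if it is holomorphic in a neighborhood of $\widehat\C\setminus V'$, vanishes at $\infty$, and
\[ \eta=\xi\circ f-f'\,\xi \]
extends holomorphically from a neighborhood of $\partial V'$ to $V'$.

\begin{lemma}\label{vertical}
The vertical functions form a space of dimension at most one.
\end{lemma}

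\begin{proof}
Let $z_*\in V'$ be the critical point and $v=f(z_*)$. Let $\mathcal Q$ and $\mathcal Q_v$ be the Banach spaces of integrable holomorphic functions on $V$ and on $V\setminus\{v\}$. Then $\mathcal Q$ has codimension one in $\mathcal Q_v$. The operator
\[ f_*:\mathcal Q\to\mathcal Q_v,\qquad f_*\varphi(y)=\sum_{z\in V',\,f(z)=y}\frac{\varphi(z)}{f'(z)^2}, \]
satisfies $\|f_*\varphi\|\le\int_{V'}|\varphi|$. As $\overline{V'}\subset V$, it is compact, and $\|f_*\varphi\|<\|\varphi\|$ for $\varphi\neq0$. So $\id-f_*$ is injective and Fredholm of index $-1$. Its range has codimension one.

Given a vertical $\xi$, let $\Gamma\subset V$ be a smooth Jordan curve close to $\partial V$. Define a continuous functional on $\mathcal Q_v$ by $\lambda_\xi(\varphi)=\oint_\Gamma(\xi-\eta(z_*))\varphi\,dy$. For $\varphi\in\mathcal Q$ we have
\[ \lambda_\xi(f_*\varphi)=\oint_{f^{-1}\Gamma}\frac{\xi\circ f-\eta(z_*)}{f'}\,\varphi\,dz
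=\oint_{f^{-1}\Gamma}\Big(\xi+\frac{\eta-\eta(z_*)}{f'}\Big)\varphi\,dz=\lambda_\xi(\varphi), \]
since $(\eta-\eta(z_*))/f'$ is holomorphic in $V'$. So $\lambda_\xi$ annihilates the range of $\id-f_*$. Finally, $\xi\mapsto\lambda_\xi$ is injective, because the values of $\lambda_\xi$ on polynomials give the Laurent coefficients of $\xi$ at $\infty$.
\end{proof}

Fix $R>\max h$. Regard $\Psi_{c',t}-\Psi_{c,t}$ as an element of the Banach space of bounded functions on $\{\rho\ge R\}$.

\begin{lemma}\label{secant}
If $c\ne c'$, then $\Psi_{c',t}-\Psi_{c,t}\ne0$. The complex line spanned by this difference converges to a line $\ell(c_0,t_0)$ as $(c,c',t)\to(c_0,c_0,t_0)$.
\end{lemma}

\begin{proof}
Suppose the difference is zero. Then $\Psi_{c,t}=\Psi_{c',t}$ near $X'$ by analytic continuation, and so $f_{c,t}=f_{c',t}$. The map $w_{c',t}^{-1}\circ w_{c,t}$ then conjugates $Q_c$ to $Q_{c'}$. It is conformal near $\infty$, hence off $K_c$, and its coefficient vanishes on $K_c$. Being normalized, it is the identity. So $c=c'$.

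Now let $(c_n,c_n',t_n)\to(c_0,c_0,t_0)$ with $c_n\ne c_n'$. Put
\[ f_n=f_{c_n,t_n},\qquad g_n=f_{c_n',t_n},\qquad H_n=\Psi_{c_n',t_n}\circ\Psi_{c_n,t_n}^{-1}. \]
By Lemma \ref{cont}, $H_n$ is holomorphic in a fixed neighborhood of $\C\setminus V'$ and tends to the identity there. Also $H_n(z)=z+O(1/z)$. Let $\varepsilon_n=\sup_{\C\setminus V'}|H_n-\id|>0$.

Choose an annular neighborhood $A$ of $\partial V'$ so thin that $f'\ne0$ on $\overline A$ and $f(\overline A)\cap\overline{V'}=\emptyset$. On $A$ we have $g_n\circ H_n=H_n\circ f_n$, and therefore
\begin{equation}\label{diff}
g_n-f_n=(H_n-\id)\circ f_n-\big(f'+o(1)\big)(H_n-\id).
\end{equation}
The first term on the right is at most $\varepsilon_n$ in modulus. So $g_n-f_n=O(\varepsilon_n)$ on $\partial V'$, and by the maximum principle on $V'$. Using (\ref{diff}) again, $H_n-\id=O(\varepsilon_n)$ on $A\cap V'$.

Thus a subsequence of $(H_n-\id)/\varepsilon_n$ converges uniformly in a neighborhood of $\widehat\C\setminus V'$. The limit $\xi$ has supremum $1$ on $\C\setminus V'$. It is vertical by (\ref{diff}), with $\eta=\lim(g_n-f_n)/\varepsilon_n$. Along the subsequence,
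\[ (\Psi_{c_n',t_n}-\Psi_{c_n,t_n})/\varepsilon_n\longrightarrow\xi\circ\Psi_{c_0,t_0}\ne0. \]
By Lemma \ref{vertical} the line spanned by the limit does not depend on the sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Given $(c_0,t_0)$, choose $\zeta_0$ such that evaluation at $\zeta_0$ does not vanish on $\ell(c_0,t_0)$. Put $v(c,t)=\Psi_{c,t}(\zeta_0)$. By Lemma \ref{secant} there are discs $N\ni c_0$ and $D\ni t_0$ on which
\[ \|\Psi_{c',t}-\Psi_{c,t}\|\le C\,|v(c',t)-v(c,t)|. \]
So for $t\in D$ the continuous map $v(\cdot,t)$ is injective on $N$. We call it a {\em chart} at time $t$. The inequality also shows that evaluation at $\zeta_0$ does not vanish on $\ell(c,t)$ for $(c,t)\in N\times D$. Hence $(\Psi_{c',t}-\Psi_{c,t})/(v(c',t)-v(c,t))$ converges as $c'\to c$. In other words, $\Psi_{c,t}$ is a holomorphic function of $v(c,t)$ for each fixed $t$. Consequently two charts at the same time differ by a conformal map, and $u$ is a holomorphic function of any chart at time $1$.

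Since $v(c,t)$ is holomorphic in $t$, the maps $v(\cdot,t)\circ v(\cdot,t_0)^{-1}$ form a holomorphic motion over $D$. Fix $c_0$ and $1<r<1/k$, and cover $\{|t|\le r\}$ by finitely many discs $D$ with a common $N$. At time $0$ the charts $\psi_c(\zeta_0)$ are holomorphic in $c$. Passing from disc to disc, we see that all charts are locally quasi-conformal in $c$. Their Beltrami coefficient $\nu_t\in L^\infty(N)$ does not depend on the chart and is holomorphic in $t$. As $\nu_0=0$ and $\|\nu_t\|_\infty\le1$, the Schwarz lemma gives $\|\nu_1\|_\infty\le1/r$.

Since $c_0$ is arbitrary, $u$ is $(1/r)$-quasi-regular on $\N_X$. Now let $r\to1/k$.
\end{proof}

\subsection{Proof of Theorem \ref{F}}

For $\varepsilon>0$, set $\mu^\varepsilon(\zeta)=\mu(\zeta)$ if the first of the points $\zeta,2\zeta,4\zeta,\dots$ lying in $X_B$ has real part greater than $\varepsilon$. Set $\mu^\varepsilon(\zeta)=0$ otherwise. Then $\mu^\varepsilon(2\zeta)=\mu^\varepsilon(\zeta)$ outside $X_B\cap\{\rho\ge\varepsilon/2\}$. This last set is contained in
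\[ X^\varepsilon=\{\rho\ge h(\theta)\}\subset Y_B,\qquad h(\theta)=\tfrac12\dist(\theta,B)+\tfrac\varepsilon4. \]
Since $\dist(2\theta,B)\le2\dist(\theta,B)$, we have $h(2\theta)<2h(\theta)$. By Proposition \ref{compact}, the function $u^\varepsilon$ associated with $\mu^\varepsilon$ is $k$-quasi-regular on $\N_{X^\varepsilon}\supset\N_{Y_B}$.

For each $c\in\N_{Y_B}$ the coefficients $\mu_c^\varepsilon$ tend to $\mu_c$ pointwise as $\varepsilon\to0$, so $u^\varepsilon(c)\to u(c)$. The maps $\Psi_c^\varepsilon$ are all univalent on one half cylinder $\{\rho>R\}$, so the area theorem bounds $u^\varepsilon$ uniformly. Hence $u$ is $k$-quasi-regular in the interior of $\N_{Y_B}$. With Lemma \ref{interior} this proves Theorem \ref{F}.\qed

\section{Wakes near the Root}\label{wakes}

\begin{maintheorem}\label{G}
The wake $\W_{p/q}$ is a quasi-disc in $\widehat\C$.
\end{maintheorem}

Let $c_0$ be the root. For $c$ near $c_0$ let $\alpha=\alpha_c$ be the continuation of the parabolic fixed point, and put $f=Q_c^q$ and $\Delta(z)=f(z)-z$. Write $f'(\alpha)=e^\Lambda$ with $\Lambda(c_0)=0$. Then $\Lambda$ is a local coordinate at $c_0$. We use
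\[ Z=\frac{2\pi i}{q\Lambda}, \]
which sends $c_0$ to $\infty$. There is only one critical point, so for $c=c_0$ there is one cycle of petals and $\Delta$ has a zero of order $q+1$ at $\alpha$. For $c\neq c_0$ this zero splits into $\alpha$ and a cycle of period $q$ of $Q_c$, whose multiplier we write as $e^{\Lambda_1}$ with $\Lambda_1$ small.

Near $\alpha$ consider the {\em Buff form}
\[ \omega=\frac{L(\Delta'(z))}{\Delta(z)}\,dz,\qquad L(x)=\frac{x}{\log(1+x)}. \]
Its residue is $1/\Lambda$ at $\alpha$ and $1/\Lambda_1$ at each point of the cycle. The form is uniformly bounded on a fixed small circle around $\alpha$, so
\begin{equation}\label{index}
2\pi i/\Lambda=qZ,\qquad 2\pi i/\Lambda_1=-Z+O(1).
\end{equation}

\begin{lemma}\label{transit}
Let $\theta\in\{\theta^-,\theta^+\}$ and $c(s)=\psi_M(i\theta+2^{-qs})$. There is an integer $j\ne0$ such that $Z(c(s))=s/j+O(1)$ as $s\to+\infty$.
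\end{lemma}

\begin{proof}
Let $c=c(s)$ with $s$ large. All constants below are independent of $s$. Parametrize the dynamical ray through the critical value by $g(\tau)=\psi_c(i\theta+2^{q\tau})$. Then $g(-s)=c$ and $g(\tau+1)=f(g(\tau))$. The map $g$ is univalent and uniformly bounded in a complex neighborhood of fixed width of $[-s,2]$. By Koebe's theorem, for $\tau\in[-s,1]$ and $\tau'\ge-s$ with $|\tau'-\tau|\le1$,
\begin{equation}\label{koebe}
|g'(\tau)|\asymp|\Delta(g(\tau))|,\qquad|g(\tau')-g(\tau)|\le C_0|\Delta(g(\tau))|,
\end{equation}
where $C_0\geq1$ depends only on $q$. The image of $g$ has bounded area. Hence, for every $\tau$,
\begin{equation}\label{area}
\sum_{n\in\mathbb Z,\ \tau+n\in[-s,1]}|\Delta(g(\tau+n))|^2\le C.
\end{equation}
Let $D_r$ be the disc of radius $r$ around $\alpha$. Fix $r$ so small that, for large $s$, we have $|\Delta'|<1/(4C_0)$ on $D_{4r}$, the zeros of $\Delta$ in $D_{4r}$ lie in $D_{r/4}$, and $g(-s),g(0)\notin D_{4r}$.

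\smallskip\noindent{\em Step 1. There is $\varepsilon>0$ such that $|\Delta(g(\tau))|\ge\varepsilon$ whenever $\tau\in[-s,0]$ and $g(\tau)\notin D_{r/2}$.}

Otherwise, along a sequence $s\to\infty$, some points $g(\tau)$ converge to a fixed point $x\ne\alpha_{c_0}$ of $Q_{c_0}^q$. This point is repelling. By (\ref{koebe}), $g(\tau-1)$ is also close to $x$, so it is the image of $g(\tau)$ under the contracting inverse branch of $f$ near $x$. We repeat this until the time lies in $[-s,-s+1)$ and apply (\ref{koebe}) once more. We obtain $c=g(-s)\to x$. But $c_0$ is not periodic under $Q_{c_0}$.

\smallskip\noindent{\em Step 2. If $[a,b]\subset[-s,0]$ and $g([a,b])\subset\overline{D_r}$, then $\int_{g([a,b])}\omega=b-a+O(1)$.}

For $z\in D_{2r}$ and $0\le\sigma\le1$, Taylor's formula gives
\[ \Delta(z+\sigma\Delta(z))=\Delta(z)\big(1+\sigma\Delta'(z)+O(\Delta(z))\big), \]
with an error term holomorphic in $z$. Since $L(x)\int_0^1(1+\sigma x)^{-1}d\sigma=1$, integration along the straight segment yields
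\[ \int_{[z,f(z)]}\omega=1+\Delta(z)\,e(z), \]
where $e$ is holomorphic and uniformly bounded on $D_{2r}$. Let $P$ be a primitive of $e$. For $z\in\overline{D_r}$ we get
\begin{equation}\label{step}
\int_{[z,f(z)]}\omega=1+P(f(z))-P(z)+O(|\Delta(z)|^2).
\end{equation}
If $z=g(\tau)\in\overline{D_r}$, then $g([\tau,\tau+1])$ lies in the closed disc of center $z$ and radius $C_0|\Delta(z)|$. On this disc $|\Delta|\ge|\Delta(z)|/2$. So we may replace the segment in (\ref{step}) by this piece of the ray, and the integral over any part of the piece is $O(1)$. Now sum (\ref{step}) over $\tau=a,a+1,\dots$. The terms in $P$ telescope, and the errors have a bounded sum by (\ref{area}).

\smallskip\noindent{\em Step 3.} By Step 1 and (\ref{area}), the set of $\tau\in[-s,0]$ with $g(\tau)\notin D_{r/2}$ has bounded measure. Consider the components $(a,b)$ of $\{\tau\in[-s,0]\mid g(\tau)\in D_r\}$ whose images meet $D_{r/2}$. Since $g'$ is bounded, each spends a definite time outside $D_{r/2}$. So their number is bounded, and their total length is $s+O(1)$.

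Each arc $g([a,b])$ is a crosscut of $D_r$. Together with an arc of $\partial D_r$ it forms a Jordan curve. By Step 2, the residue theorem and (\ref{index}), $b-a$ is an integer multiple of $Z$ up to a bounded error. Summing,
\[ s=j(s)\,Z(c(s))+O(1),\qquad j(s)\in\mathbb Z. \]
As $Z(c(s))$ is continuous and tends to $\infty$, the integer $j(s)$ is constant for large $s$. It is not zero because $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{G}]
The function $z(s)=Z(c(s))$ is univalent in a half strip around a real half line. By Lemma \ref{transit} there is $l$ such that $|z(s)-z(s')|\asymp|s-s'|$ whenever $|s-s'|\ge l$. Koebe's theorem then gives the same estimate for $|s-s'|\le l$. So in the coordinate $Z$ each boundary ray ends as a bi-Lipschitz image of a half line, at bounded distance from a real half axis.

The two half axes are opposite. Indeed, near $Z=\infty$ the region $\operatorname{Im}Z<0$ lies in $\Omega_0$. By (\ref{index}) a region $\operatorname{Im}Z>C$ lies in $\Omega_{p/q}$. The two rays separate these regions, which they could not do if both went to infinity in the same direction.

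Hence near $Z=\infty$ the boundary of the wake is a bi-Lipschitz image of the two ends of $\R$, so it is a quasi-arc near $c_0$. At $c=\infty$ it consists of two analytic arcs meeting at a nonzero angle, and elsewhere it is analytic. It is therefore a quasi-circle.
\end{proof}

\section{Surgery: Proof of Theorem \ref{A}}\label{surgery}

\subsection{Idea of the Proof}

Assume $q\ge3$; for $q=2$ there is nothing to prove. We pass from $p/q$ to $p'/q$ directly, without the polynomials of higher degree used in \cite{BF1}. The new map is $Q_c$ followed by a quasi-conformal rotation by $p'-p$ sectors around $\alpha_c$. Its invariant Beltrami coefficient has the form studied in Sect.~\ref{families}, and the new parameter is $u(c)$. Theorem \ref{F} shows that the resulting map is quasi-conformal in the wake, and Theorem \ref{G} extends it to the plane. Primes denote objects belonging to $p'/q$.

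\subsection{The Circle and the Half Cylinder}

Let $\kappa_i:J_i\to J_0$ be the affine bijection given by $k_i$ doublings, where $0\le k_i\le q-1$. Note that $k_p=q-1$. The set $B=O\cup(O+\frac12)$ cuts $J_0$ into $q+1$ arcs. The $j$-th of them, $0\le j\le q$, is mapped by doubling onto $J_{p+j}$, and then by $\kappa_{p+j}$ onto $J_0$. This is the first return map to $J_0$.

Let $\Theta:J_0\to J_0'$ be the increasing homeomorphism conjugating the two first return maps. Extend it to $\T$, and define a homeomorphism $S$ of $\T$, by
\[ \Theta=(\kappa_i')^{-1}\circ\Theta\circ\kappa_i,\qquad S=\kappa_{i+p'-p}^{-1}\circ\kappa_i\qquad\text{on }J_i. \]
Then
\begin{equation}\label{conj}
2\Theta(\theta)=\Theta(S(2\theta)).
\end{equation}
On $J_0$ this restates the conjugacy. On $J_i$, $i\ne0$, it follows from $\kappa_i(\theta)=\kappa_{i+p}(2\theta)$ and the analogous identity for $p'$. By (\ref{conj}), $\Theta$ commutes with $\theta\mapsto\theta+\frac12$.

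The map
\[ \widetilde\Theta=\Theta\circ S=(\kappa'_{p'})^{-1}\circ\Theta\circ\kappa_p:\ J_p\longrightarrow J'_{p'} \]
is the map $\Theta^q_{pp'}$ of \cite[Sect.~7]{BF1}. By \cite[Theorem C]{BF1}, if the parameter ray with strictly preperiodic argument $\theta\in J_p$ lands at $c$, then the one with argument $\widetilde\Theta(\theta)$ lands at $\Phi(c)$. We extend $\widetilde\Theta$ to $\R$ by repeated reflection in the endpoints, and we lift $\Theta$ to $\R$.

\begin{lemma}
$\Theta$ and $\widetilde\Theta$ are quasi-symmetric.
\end{lemma}

\begin{proof}
Call the $J_i$ arcs of level $0$. Define arcs of level $n$ by pulling back $J_0$ under $n$ first returns and under the $\kappa_i$. Each arc occupies a fraction between $2^{-q}$ and $\frac12$ of its parent. The first and last children both occupy exactly $2^{-q}$. So adjacent arcs of the same level have lengths within a factor $2^q$. The same holds for $p'$, and $\Theta$ matches the arcs of each level.

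Take two small adjacent intervals of equal length. Let $n$ be the least level of an arc contained in their union. The union is covered by two adjacent arcs of level $n-1$, and each interval contains an arc of level $n+n_0$, where $n_0$ depends only on $q$. So the images have comparable lengths. Large intervals cause no difficulty, since $\Theta-\id$ is periodic. The same proof applies to $\widetilde\Theta$.
\end{proof}

Let $m$ be the mean value of $\Theta-\id$. On the line $\rho=1$ we have $E_\Theta(\zeta)=\zeta+im$. Define a quasi-conformal homeomorphism $E$ of $\Hh$ by
\[ E(\zeta)=\begin{cases}E_\Theta(\zeta)&\rho\le1,\\ \zeta+im(2-\rho)&1\le\rho\le2,\\ \zeta&\rho\ge2.\end{cases} \]
Let $\mu$ be its Beltrami coefficient.

The complement of $X_O$ is the union of the triangles $T(J_i)$, and $X_B=\{\zeta\mid2\zeta\in X_O\}$. Extend $\kappa_i$ and $S$ affinely to the triangles. By (E1), $E\circ\kappa_i=\kappa_i'\circ E$ on $T(J_i)$, so $\kappa_i$ and $S$ preserve $\mu$. By (E1) and (\ref{conj}), $2E(\zeta)=E(S(2\zeta))$ for $\zeta\notin X_B$. Hence $\mu$ is $X_B$-invariant.

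Since $E$ commutes with $\zeta\mapsto\zeta+\frac i2$, the formula
\[ S(2\zeta)=E^{-1}(2E(\zeta)) \]
extends $S$ to a quasi-conformal homeomorphism of $\Hh$. This extension permutes the triangles, so it preserves $X_O$. It is the identity for large $\rho$.

\subsection{Dynamical Plane}

Let $\N=\W_{p/q}\cap\N_{Y_B}$. This is the wake minus the images under $\psi_M$ of two closed sectors at $i\theta^\pm$. These images accumulate on $M$ only at the root, so $\N$ is an open set containing $M_{p/q}$.

Let $c\in\N$. The rays with arguments in $O$ land at $\alpha_c$. By Lindel\"of's theorem, applied in the larger sectors of $Y_B$, the sectors of $\psi_c(X_O)$ also end at $\alpha_c$. So the complement of $\psi_c(X_O)\cup\{\alpha_c\}$ consists of $q$ Jordan domains $R_i$. The boundary of $R_i$ is formed by $\alpha_c$ and the image of the two sides of $T(J_i)$.

For $i\ne0$, the polynomial maps $\partial R_i$ homeomorphically onto $\partial R_{i+p}$, hence $R_i$ conformally onto $R_{i+p}$. In particular $R_i$ is disjoint from $\psi_c(X_B)$, and this map preserves $\mu_c$. Thus $\kappa_{i,c}=Q_c^{k_i}:R_i\to R_0$ is a conformal isomorphism preserving $\mu_c$. Define
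\[ S_c=\begin{cases}\psi_c\circ S\circ\psi_c^{-1}&\text{on }\psi_c(X_O),\\ \kappa_{i+p'-p,c}^{-1}\circ\kappa_{i,c}&\text{on }R_i,\end{cases}\qquad S_c(\alpha_c)=\alpha_c. \]
The definitions agree on the common boundaries, which are analytic except at finitely many points. So $S_c$ is a quasi-conformal homeomorphism of $\C$.

\begin{lemma}\label{poly}
For $c\in\N$ we have $w_c\circ S_c\circ Q_c\circ w_c^{-1}=Q_{u(c)}$, and $\Psi_c=\psi_{u(c)}$ for large $\rho$.
\end{lemma}

\begin{proof}
The quasi-regular map $S_c\circ Q_c$ preserves $\mu_c$. On $\psi_c(X_B)$ this is because it is conjugate by $\psi_c$ to $E^{-1}(2E(\zeta))$. Elsewhere, $Q_c$ preserves $\mu_c$, and so does $S_c$ on each $R_i$. Hence its conjugate by $w_c$ is a quadratic polynomial. As $S_c$ is the identity near $\infty$ and $w_c$ is normalized, the polynomial has the form $Q_a$, with $\psi_a=\Psi_c$ for large $\rho$. By (\ref{defu}), $a=u(c)$.
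\end{proof}

Let $\widetilde E=E_{\widetilde\Theta}$. By (E1), $\widetilde E=E\circ S$ on $T(J_p)$.

\begin{lemma}\label{outside}
For $c\in\N\setminus M$ we have $u(c)=\psi_M(\widetilde E(\zeta(c)))$.
\end{lemma}

\begin{proof}
Write $a=u(c)$ and $\zeta_1=S(\zeta(c))\in T(J_{p'})$. Since $k_p=q-1\geq k_{p'}$, we have $\operatorname{Re}\zeta_1\ge\rho(c)$. So the horizontal half line $\gamma$ starting at $\zeta_1$ lies in $\Hh_c$. Moreover $c\in R_p$, $\psi_c(\zeta_1)\in R_{p'}$ and $\kappa_{p',c}(\psi_c(\zeta_1))=\kappa_{p,c}(c)$. Thus $\psi_c(\zeta_1)=S_c(c)$, which is the critical value of $S_c\circ Q_c$.

The map $\chi=\Psi_c\circ E^{-1}$ is holomorphic on $E(\Hh_c)$, equals $\psi_a$ for large $\rho$, and sends $E(\zeta_1)$ to the critical value $a$. The Green function of $Q_a$ composed with $\chi$ equals $2\pi\rho$ for large $\rho$. By analytic continuation this holds all along $E(\gamma)$. So $a\notin M$ and $\rho(a)=\operatorname{Re}E(\zeta_1)$. By (E2), the path $E(\gamma)$ stays in $\{\rho\ge\rho(a)\}\subset\Hh_a$. Hence $\chi=\psi_a$ along it, and $\zeta(a)=E(\zeta_1)=\widetilde E(\zeta(c))$.
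\end{proof}

\subsection{Parameter Plane}

Define $F$ on $\W_{p/q}$ by
\[ F(c)=\begin{cases}u(c)&c\in\N,\\ \psi_M(\widetilde E(\zeta(c)))&c\in\W_{p/q}\setminus M.\end{cases} \]
The two open sets cover the wake, and the formulas agree on the overlap by Lemma \ref{outside}. By (E3), $F$ maps $\W_{p/q}\setminus M$ quasi-conformally onto $\W_{p'/q}\setminus M$. By Theorem \ref{F}, $F$ is quasi-regular on the whole wake and holomorphic in the interior of the limb.

We claim that $F=\Phi$ on $M_{p/q}$. Let $c\in M_{p/q}$ be a Misiurewicz point with external argument $\theta$. The image under $F$ of the ray of argument $\theta$ converges to $F(c)$. It is the image under $\psi_M$ of a curve ending at $i\widetilde\Theta(\theta)$. By Lindel\"of's theorem the ray of argument $\widetilde\Theta(\theta)$ lands at $F(c)$, so $F(c)=\Phi(c)$. By density, $F=\Phi$ on $\partial M\cap\W_{p/q}$. On a component of the interior of the limb, $F-\Phi$ is bounded and holomorphic, and it tends to $0$ at every boundary point except possibly the root. So it vanishes, which proves the claim.

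Thus $F:\W_{p/q}\to\W_{p'/q}$ is a quasi-regular bijection, that is, a quasi-conformal homeomorphism. By Theorem \ref{G} it extends to a quasi-conformal homeomorphism of the sphere, which fixes $\infty$. This proves Theorem \ref{A}.\qed

\section{Involutions: Proof of Theorem \ref{B}}\label{invol}

Take $p'=q-p$ in Theorem \ref{A} and put $I(c)=\overline{F(c)}$. This is the required extension of $\mathcal I_{p/q}$. It is quasi-symmetric, reverses orientation, and fixes the closed arc of symmetry $\Gamma$ pointwise.

Let $a,b\in\Gamma$ and $d=|a-b|$. Consider a component of the complement of the segment $[a,b]$ in the subarc of $\Gamma$ from $a$ to $b$. Together with a piece of the segment it forms a Jordan curve $\gamma$. By quasi-symmetry, $\gamma$ and $I(\gamma)$ differ only inside the disc $D$ of center $a$ and radius $C_1d$, and $I(z)\notin D$ whenever $|z-a|>C_2d$. For such $z\notin\gamma$ the winding numbers satisfy
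\[ \operatorname{wind}(\gamma,I(z))=\operatorname{wind}(I(\gamma),I(z))=-\operatorname{wind}(\gamma,z). \]
A Jordan curve cannot have both $1$ and $-1$ as winding numbers, so $z$ lies outside $\gamma$. Hence the subarc from $a$ to $b$ stays within $\max(1,C_2)\,d$ of $a$. So $\Gamma$ has bounded turning, that is, it is a quasi-arc.\qed

\section{Branch Points: Proof of Theorems \ref{C}, \ref{D} and \ref{E}}\label{branch}

\subsection{Combinatorial Background}

The {\em arc} of a wake is the open interval of arguments of the rays in it. Its length is denoted by $|W|$. Two wakes are nested or disjoint. Call a subwake {\em branching} if its denominator is at least $3$. We use the following known results.

\begin{itemize}
\item[(B1)] \cite{Mi} Let $W$ be a branching wake with denominator $s$. The ends of its arc belong to one periodic cycle $O_W$, which avoids the arc. For $c\in W$ the rays with arguments in $O_W$ land on a repelling cycle, and each point of this cycle has exactly $s$ rays. Every repelling cycle with at least three rays at each point arises in this way.

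\item[(B2)] \cite{DH1,T,S} The parameter rays landing at a Misiurewicz point $x$ have the same arguments as the rays landing at the critical value of $Q_x$. The forward images of the latter lie in the sector which contains the critical point. Each sector between the parameter rays contains exactly one component of $M\setminus\{x\}$. If rational arguments tend to an argument of $x$, the landing points tend to $x$.

\item[(B3)] \cite[Theorem 2.1]{S} Let $c\in M$. Two parameter rays with strictly preperiodic arguments land together and separate $c$ from $0$ if and only if the corresponding rays of $Q_c$ land together and are {\em characteristic}. This means that they separate the critical value from the critical point and from their own forward images.

\item[(B4)] \cite[Theorem 2.2]{S} Given two Misiurewicz points, either one separates the other from $0$, or they lie in different sectors (not containing $0$) at a Misiurewicz point, or in different subwakes of a hyperbolic component. Misiurewicz points and points in the closure of a hyperbolic component have trivial fibers \cite{S}, so they are not in the closure of a non-hyperbolic component of $\operatorname{int}M$. The part of $M$ in the closed wake of $\Omega$ is the union of $\overline\Omega$ and the limbs of $\Omega$, which are connected \cite{H}.

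\item[(B5)] \cite{D,Ha,Mi} Let $\Omega$ have period $m\ge2$, and let its wake have the arc $(0.\overline{\mathbf a},0.\overline{\mathbf b})$, where $\mathbf a,\mathbf b$ are binary words of length $m$. Tuning is a homeomorphism $\tau_\Omega$ from $M$ onto a copy of $M$ with main component $\Omega$. It preserves hyperbolic components, internal arguments and Misiurewicz points. On external arguments it acts by the substitution $0\mapsto\mathbf a$, $1\mapsto\mathbf b$. If $x$ is a Misiurewicz point without dyadic argument, this gives all arguments of $\tau_\Omega(x)$.
\end{itemize}

The substituted arguments form a Cantor set $C_\Omega$ in the closed arc, invariant under multiplication by $2^m$. Its gaps are
\[ G_{\mathbf w}=(0.\mathbf w\mathbf a\overline{\mathbf b},\ 0.\mathbf w\mathbf b\overline{\mathbf a}), \]
where $\mathbf w$ is a word of $n\geq0$ letters $\mathbf a,\mathbf b$. Multiplication by $2^{mn}$ maps $G_{\mathbf w}$ onto $G_\emptyset$, and $G_\emptyset$ lies in the arc of the $1/2$-subwake. The two ends of a gap are arguments of one point, called a {\em tip} of $\Omega$ or of its wake. Tips are the images of the dyadic Misiurewicz points. These have only one ray, so a tip does not disconnect the copy. The {\em main tip} is the one belonging to $G_\emptyset$.

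A {\em branch point} is a Misiurewicz point $x$ with at least three rays, and its {\em order} is the number of rays. By (B1) and (B2), its arguments fall into $O_{W(x)}$ for a branching wake $W(x)\ni x$, whose denominator is the order of $x$. The tips of a branching wake $W$ are branch points with $W(x)=W$. We write $x<y$ if $x$ separates $y$ from $0$ in $M$.

For a wake or a branch point, let $\Den(\cdot)$ be the set of denominators of the branching wakes containing it. The arc of a branching subwake of $\Omega$ lies on one side of $G_\emptyset$. So it is at most $2^{-m}$ times as long as the arc of $\Omega$. Hence $|W_1|\le|W|/4$ for branching wakes $W_1\subsetneq W$, and only finitely many branching wakes contain a given wake or branch point. On the other hand $|G_\emptyset|\ge|W|/2$ for the main gap of $W$. Therefore
\begin{equation}\label{maintip}
\Den(y)=\Den(W)\quad\text{for the main tip $y$ of a branching wake $W$.}
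\end{equation}

\begin{lemma}\label{hub}
Let $Y$ be a point of $M$ or the closure of a non-hyperbolic component of $\operatorname{int}M$. If $0$ and two Misiurewicz points lie in three different components of $M\setminus Y$, then $Y$ is a Misiurewicz point.
\end{lemma}

\begin{proof}
By (B4) there is a set $Z$, either a Misiurewicz point or the closure of a hyperbolic component, with the following property. Each of the three points lies in $Z$ or in a closed branch of $M$ cut off by two rays landing on $Z$, and no two lie in the same branch. Suppose $Y\ne Z$. Then $Y$ is disjoint from $Z$, or it is one point of the closed disc $Z$. So $Z\setminus Y$ is connected and $Y$ meets at most one of these branches. Two of the three points are then connected in $M\setminus Y$, a contradiction.
\end{proof}

Suppose $M\setminus\{x\}$ has at least three components. Split it into three nonempty relatively open sets. Each meets $\partial M$, so each contains a Misiurewicz point. By Lemma \ref{hub}, $x$ is a branch point. Thus branch points and their orders are topological notions. The same holds in the closure $\overline L$ of a limb $L$, because collapsing the connected set $M\setminus L$ to the root is a retraction $M\to\overline L$. In $\overline L$, the relation $x<y$ means that $x$ separates $y$ from the root.

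\subsection{A Topological Invariant}

Call a branch point $x$ {\em isolated} if it is not a limit of branch points $x_n<x$. For a branch point $b$, define $\mathcal S(b)$ to be the set of orders of those branch points $b'\ge b$ for which no isolated branch point $x$ satisfies $b<x\le b'$.

\begin{lemma}\label{tips}
Let $x$ be a branch point in a branching wake $W$, with $W\subset W(x)$. Then $y\le x$ for some tip $y$ of $W$. If $W$ is the smallest branching wake containing $x$, then $y$ is isolated.
\end{lemma}

\begin{proof}
Let $W$ be the wake of $\Omega$, of period $m$, and let $\varphi$ be an argument of $x$. If $\varphi$ lies in a gap of $C_\Omega$, take the tip of that gap. Otherwise the orbit of $\varphi$ under multiplication by $2^m$ stays in $C_\Omega$ and reaches $O_{W(x)}$. By (B1) it can do so only at an end of the arc of $W$. Then $\varphi$ is an end of a gap and $x$ is a tip.

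Now let $W$ be the smallest branching wake containing $x$, and suppose $x'<y$ is a branch point in $W$. Since $W(x')$ contains $x$, it contains $W$. By the first part some tip $y'$ satisfies $y'\le x'<y$. This is impossible, because a tip does not disconnect the copy. So all branch points below $y$ lie outside the open set $W$.
\end{proof}

\begin{lemma}\label{accum}
If $b<x$ are branch points and $b\in W(x)$, then $x$ is not isolated.
\end{lemma}

\begin{proof}
Let $(\theta^-,\theta^+)$ be the arc of $W(x)$ and $N$ the period of its ends. Let $(b^-,b^+)$ be the arc of the sector at $b$ containing $x$, and let $x^\pm$ be the extreme arguments of $x$. Thus
\[ \theta^-<b^-<x^-<x^+<b^+<\theta^+. \]
We work in the plane of $Q_x$, whose Julia set is locally connected. The rays $\theta^\pm$ land together at a periodic point $z_0$. By (B3) the rays $b^\pm$ form a characteristic pair. Let $\Sigma_0$ be the closed region between the two pairs.

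Let $\theta_j^\pm\in O_{W(x)}$ be the $j$-th preimages of $\theta^\pm$, and consider the arcs
\[ [\theta_j^-,\ \theta_j^-+2^{-j}(b^--\theta^-)],\qquad[\theta_j^+-2^{-j}(\theta^+-b^+),\ \theta_j^+]. \]
Each contains only one point of $O_{W(x)}$, as is seen by applying $j$ doublings. So if $N\nmid j$ they avoid $(\theta^-,\theta^+)$. If $N\mid j$ they lie in the arcs for $j=0$. In both cases they avoid $(b^-,b^+)$.

By induction we can therefore pull $\Sigma_0$ back univalently along the cycle. The $j$-th pull-back consists of the points between two ray pairs, its rays have arguments in these two arcs, and so it does not contain the critical value. Taking $j=nN$ we obtain ray pairs with arguments $\theta^-+\delta_n^-$ and $\theta^+-\delta_n^+$, where $\delta_n^\pm\searrow0$. Their entire forward orbits avoid $(b^-,b^+)$.

The rays of the cycle are permuted transitively. So there is $k$ with $2^kx^+=\theta^-$ and $2^kx^-=\theta^+$ in $\T$. The map $Q_x^k$ is injective near $x$. Hence for large $n$ the rays
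\[ x^--2^{-k}\delta_n^+\quad\text{and}\quad x^++2^{-k}\delta_n^- \]
land together. Their first $k$ images are close to images of $x^\pm$, which lie outside $[x^-,x^+]$ by (B2). The later images avoid $(b^-,b^+)$. So this pair is characteristic for large $n$.

By (B3) the corresponding parameter rays land at a point $x_n<x$, and $x_n\to x$ by (B2). The arguments of $x_n$ fall into $O_{W(b)}$, and $x_n\in W(b)$. So $x_n$ is a branch point.
\end{proof}

\begin{proposition}\label{invariant}
$\mathcal S(b)=\Den(b)$ for every branch point $b$.
\end{proposition}

\begin{proof}
Let $b'\ge b$ have order $s\notin\Den(b)$. Then $b\notin W(b')$, so the smallest branching wake containing $b'$ does not contain $b$. Lemma \ref{tips} gives an isolated point $y$ with $b<y\le b'$. This proves $\mathcal S(b)\subset\Den(b)$.

Conversely, let $W\ni b$ be a branching wake with denominator $s$. Let $A$ be the arc of a sector at $b$ which does not contain $0$. Then $A\cap O_W=\emptyset$. Choose $\varphi\in A$ with $2^n\varphi\in O_W$ and $n$ minimal. The ray $\varphi$ lands at a branch point $b'>b$ of order $s$.

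We claim that every branching wake containing $b'$ contains $b$. If not, $b'$ lies in a branching subwake of a component $\Omega$ whose closed arc is contained in $A$. Let $m$ be the period of $\Omega$. We have $\varphi\notin C_\Omega$, since otherwise its orbit under multiplication by $2^m$ would stay in $A$ and never reach $O_W$. So $\varphi\in G_{\mathbf w}$ for some $\mathbf w$. Here $\mathbf w\ne\emptyset$, because $G_\emptyset$ belongs to the $1/2$-subwake. But then a forward image of $\varphi$ lies in $G_\emptyset\subset A$, against the minimality of $n$.

If $x$ is a branch point with $b<x\le b'$, then $W(x)$ contains $b'$, and hence $b$. By Lemma \ref{accum}, $x$ is not isolated. So $s\in\mathcal S(b)$.
\end{proof}

For a limb $L=M\cap W$ put $\Den(L)=\Den(W)$.

\begin{proposition}\label{limbs}
If $L$ and $L'$ are limbs of arbitrary hyperbolic components, and their closures are homeomorphic, then $\Den(L)=\Den(L')$.
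\end{proposition}

\begin{proof}
Let $\phi:\overline L\to\overline{L'}$ be a homeomorphism, and let $c_1$ be the preimage of the root of $L'$. Let $L=M\cap W$, where $W$ is the wake of $\Omega$. Choose two branching subwakes of $\Omega$ which do not contain $c_1$ and have different denominators $s_1,s_2$. Let $y_1,y_2$ be their main tips.

No point of these subwakes separates $c_1$ from the root of $L$. So $\phi$ preserves the relation $<$ on them, and $\mathcal S(\phi(y_i))=\mathcal S(y_i)$. By Proposition \ref{invariant} and (\ref{maintip}),
\[ \Den(L')\subset\Den(\phi(y_i))=\Den(y_i)=\Den(L)\cup\{s_i\},\qquad i=1,2. \]
Hence $\Den(L')\subset\Den(L)$. The other inclusion follows by symmetry.
\end{proof}

\subsection{Proof of Theorems \ref{C} and \ref{D}}

The closure of a limb is its one-point compactification. So a homeomorphism between limbs extends to the closures and sends root to root.

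\begin{proof}[Proof of Theorem \ref{C}]
Theorem \ref{A} gives $1\Rightarrow4$, and $4\Rightarrow2\Rightarrow3$ is clear. We have $\Den(M_{p/q})=\{q\}$ for $q\ge3$ and $\Den(M_{1/2})=\emptyset$. So Proposition \ref{limbs} gives $3\Rightarrow1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By invariance of domain, $\phi(\Omega)$ is a component of $\operatorname{int}M$. If its closure contains the root of the limb, it is hyperbolic by (B4). Otherwise take branch points in two different subwakes of $\Omega$. The closure of $\phi(\Omega)$ separates their images from each other and from $0$. So $\phi(\Omega)$ is hyperbolic by Lemma \ref{hub}.

By (B4), $\phi$ sends the root of $\Omega$ to the root of $\phi(\Omega)$, and the limbs of $\Omega$ onto those of $\phi(\Omega)$. Let $\mathcal D$ be the finite set $\Den$ of the wake of $\Omega$. The $r/s$-limb of $\Omega$ has invariant $\mathcal D\cup\{s\}$ for $s\ge3$, and $\mathcal D$ for $s=2$. By Proposition \ref{limbs}, $\phi(\Omega)$ has the same set $\mathcal D$, and $\phi$ preserves every denominator $s\geq3$ outside $\mathcal D$.

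So the induced homeomorphism of $\T$ fixes $0$ and, for all large $s$, permutes the fractions with denominator $s$. If it preserves orientation, it fixes all these fractions and is the identity. Otherwise it is $t\mapsto-t$.
\end{proof}

\subsection{Proof of Theorem \ref{E}}

Let $x<y$, where $x$ is a branch point of order $s$. Number the sectors at $x$ cyclically modulo $s$, giving the number $0$ to the one containing the origin. The {\em turn} at $x$ towards $y$ is the number of the sector containing $y$, taken up to sign. A homeomorphism between neighborhoods of limbs preserves or reverses the cyclic order of the branches at $x$, so it preserves turns.

In the next lemma $O$ and $J_i$ refer to the rotation number $r/s$, and $\beta$ is the landing point of the dynamical ray of argument $0$.

\begin{lemma}\label{turn}
Let $s\ge3$, and let $c\in M_{r/s}$ have a dyadic argument $\theta$.
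\begin{enumerate}
\item Some branch point $x<c$ of order $s$ has turn $\pm r$ towards $c$.
\item If $2^{s-1}\theta=0$ in $\T$, then $\W_{r/s}$ is the only branching wake containing $c$, and every branch point $x<c$ has order $s$ and turn $\pm r$ towards $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Represent the points $\varphi\in O$ in $(\theta-1,\theta)$. Since $\theta\in J_r$, exactly $r$ of them are positive. On the complement of the closed ray $\theta$, the inverse branch of $Q_c$ fixing $\beta$ halves these arguments. So for each $n$ the $s$ rays $2^{-n}\varphi$ land together, at a point which tends to $\beta$.

If $Q_c^k(c)=\beta$, then for large $n$ the rays $\theta+2^{-n-k}\varphi$ also land together. Their forward images stay at a definite distance from $\theta$. So any two of them on opposite sides of $\theta$ form a characteristic pair. By (B3) all $s$ parameter rays land at one point $x<c$, which has order $s$. There are $r$ rays on one side of $\theta$, so the turn is $\pm r$.

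2. The points $c,Q_c(c),\dots,Q_c^{s-1}(c)=\beta$ lie in the $s$ different sectors at $\alpha$. The Hubbard tree is the star which joins them to $\alpha$, and $0$ and $-\alpha$ lie in the interior of the arm $[\alpha,\beta]$. If a branching wake contains $c$, its cycle has a point on $[0,c]$. The branches at that point are permuted transitively, so it is a branch point of the tree. Hence the cycle is $\{\alpha\}$ and the wake is $\W_{r/s}$.

Let $x<c$ be a branch point. Then $W(x)=\W_{r/s}$. By (B3) the $s$ arguments of $x$ are those of a strictly preperiodic point $\hat x$ in the interior of $[0,c]$, whose orbit avoids the critical point. This orbit stays in the tree and reaches $\alpha$ through $-\alpha$. The two branches of the tree at $\hat x$ are therefore mapped to the two branches at $-\alpha$. These in turn are mapped to the branches at $\alpha$ leading to $c$ and to $\beta$, which correspond to $J_r$ and $J_0$. So the turn is $\pm r$.
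\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $L=M\cap W$ and $L'=M\cap W'$ be the two limbs of $\Omega_{p/q}$, and let $\tau=\tau_{\Omega_{p/q}}$. Suppose that $\phi:L\to L'$ extends to a homeomorphism between neighborhoods.

The arc $J_r$ is mapped onto $J_0\ni0$ by $s-1$ doublings. So there is a point $c\in M_{r/s}$ as in part 2 of Lemma \ref{turn}. Its image $y=\tau(c)\in L$ is a tip of $\W_{p/q}$ and has order $q$. Every point of $L$ below $y$ lies in the connected set $\tau(M)$. So by (B5) and Lemma \ref{turn}, all branch points $x<y$ in $L$ have order $s$ and turn $\pm r$ towards $y$. For the same reason $y$ lies in no branching wake strictly inside $W$.

By Theorem \ref{D}, $\phi(y)$ lies in no branching wake strictly inside $W'$. It has order $q\ne s$, so $W(\phi(y))=\W_{p/q}$. By Lemma \ref{tips}, a tip $y'$ of $\W_{p/q}$ satisfies $y'\le\phi(y)$. This tip lies in $L'$, because the ends of the arc of $W'$ are periodic points of $C_{\Omega_{p/q}}$. It has order $q$, whereas all branch points of $L'$ below $\phi(y)$ have order $s$. Hence $\phi(y)=y'=\tau(c')$ for some $c'\in M_{r'/s}$ with dyadic argument.

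By part 1 of Lemma \ref{turn} and (B5), some branch point of $L'$ has turn $\pm r'$ towards $\phi(y)$. Its preimage under $\phi$ has turn $\pm r$ towards $y$. So $r'\equiv\pm r\pmod s$, contrary to the hypothesis.
\end{proof}

\end{document}
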